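\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lambda_{cr}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle}

\title{On the growth of small voids and the selection of cavitating solutions in nonlinear elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the radial motion of a compressible neo-Hookean solid that is initially at rest, is uniformly stretched by a factor $\lambda$, and contains a traction-free void of radius $\eps$. For every entropy solution, the radius of the void remains of order $\eps$ if $\lambda$ is below Ball's critical stretch, and is comparable to $\eps+t$ if $\lambda$ is above it. The constants are independent of $\eps$. Hence the limit $\eps\to0$ selects the uniform deformation exactly when $\lambda\le\lc$. For $\lambda>\lc$ every limit has a cavity that opens at $t=0$ and expands at a linear rate. We assume no self-similarity, smallness or absence of shocks, and we construct solutions to which the result applies.
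\end{abstract}

\section{Introduction}

A homogeneous hyperelastic solid of unit density moves according to
\[
y_{tt}=\operatorname{div}\frac{\partial W}{\partial F}(\nabla y),\qquad y:\RR^3\times\RR_+\to\RR^3 .
\]
If the stored energy $W$ is isotropic, the system has radial solutions $y=w(R,t)x/R$, $R=|x|$. With $\Phi(a,b)=W(\operatorname{diag}(a,b,b))$, their amplitude obeys
\begin{equation}\label{pde}
R^2w_{tt}=\partial_R\Big(R^2\Phi_a\big(w_R,\tfrac wR\big)\Big)-R\,\Phi_b\big(w_R,\tfrac wR\big).
\end{equation}
Every uniform deformation $w=\lambda R$ is a solution.

Ball \cite{B} discovered that beyond a critical stretch $\lc$ there are equilibria with a cavity and with less energy than the uniform state. In statics their physical meaning is well understood. They are the limits of the equilibria of a body with a pre-existing void, as the radius of the void tends to zero \cite{HA,S1,SST}.

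Much less is known in dynamics. Pericak-Spector and Spector \cite{PS1,PS2} found self-similar entropy solutions in which a cavity emerges from the uniform state, so the initial value problem has more than one solution. Miroshnikov and Tzavaras \cite{MT} proved that these solutions carry a precursor shock and that their branch issues from $\lc$. Giesselmann and Tzavaras \cite{GT} showed that spatial averaging attaches an energetic cost to the cavity, which favors the uniform state. These works examine particular solutions. They do not decide whether a natural perturbation of the uniform state develops into a cavity. The last section of \cite{MT} poses the problem of explaining how the uniform state loses stability, and what this has to do with $\lc$. For incompressible solids the radial problem reduces to an ordinary differential equation \cite{KJ,CH}. A compressible solid radiates waves of large amplitude, and these form shocks.

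Our objective is to answer this question for the basic imperfection, a small void. We consider \eqref{pde} for $R>\eps$ with
\begin{equation}\label{void}
w=\lambda R\quad\text{for }t\le0,\qquad \Phi_a=0\quad\text{at }R=\eps\text{ for }t>0 .
\end{equation}

We now describe the results. As in \cite{PS1}, the stored energy is
\begin{equation}\tag{H0}
W(F)=\tfrac12|F|^2+h(\det F).
\end{equation}
We assume that $h\in C^4(0,\infty)$ and that, for some $\gamma>0$ and $1<\beta<2$,
\begin{align}
&h''>0,\qquad h'''<0,\tag{H1}\\
&h''(\delta)\asymp\delta^{-2-\gamma}+\delta^{\beta-2},\qquad \delta|h'''|+\delta^2|h''''|\lesssim h''.\tag{H2}
\end{align}
Here $\lesssim$ denotes inequality up to a constant and $\asymp$ a two-sided bound. An example is $A\delta^\beta+B\delta^{-\gamma}$ plus any affine function, with $A,B>0$. The uniform state is always taken to be in tension, $\Phi_a(\lambda,\lambda)>0$. This is automatic for $\lambda\ge\lc$.

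Let $r(t)=w(\eps,t)$ be the current radius of the void. Theorem \ref{main} states that every entropy solution of \eqref{pde}, \eqref{void} satisfies, for all $t\ge0$,
\[
\begin{aligned}
r(t)&\asymp\eps &&\text{if }\lambda<\lc,\\
r(t)&\lesssim\eps+\eps^{1/3}t^{2/3} &&\text{if }\lambda=\lc,\\
r(t)&\asymp\eps+t &&\text{if }\lambda>\lc,
\end{aligned}
\]
with constants that depend only on $h$ and $\lambda$. Thus above $\lc$ the uniform deformation is not a limit of motions of slightly imperfect bodies, although it is a smooth solution for a polyconvex energy. Every such limit cavitates (Corollary \ref{select}).

The main point is the lower bound for $\lambda>\lc$. An energy argument shows that growth is favorable. It does not exclude that the void oscillates forever, collapses, or grows arbitrarily slowly. The proof has three parts.
\begin{itemize}
\item Above $\lc$ no equilibrium joins a free surface to the far field. This forces a definite amount of kinetic energy near the void, at the scale of its current radius.
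\item The scaling identity of elasticity, used in statics by Knops and Stuart \cite{KS}, is combined with the energy inequality to turn this kinetic energy into growth. This works once $r\gg\eps$.
\item A void cannot remain of size $\eps$, because persistent motion would have to radiate an infinite amount of energy. This is a local decay argument in the spirit of Morawetz \cite{Mo}. Waves of large amplitude are controlled through genuine nonlinearity.
\end{itemize}

We know of no published existence theorem that covers \eqref{pde}, \eqref{void}. The difficulties are discussed in \cite{GMT}, and a variational scheme with positive Jacobians was given in \cite{MT0}. Recent large-data results concern viscous models \cite{V1,V2} or measure-valued solutions \cite{MV}. We therefore include a construction. It adapts the time discretization of Demoulini, Stuart and Tzavaras \cite{DST} and the compensated compactness method of Tartar, DiPerna and Shearer \cite{T,D,Sh}.

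The article is organized as follows. Section \ref{s2} treats the energy, the equilibria and the notion of solution. Solutions are constructed in Section \ref{s3}. Sections \ref{s4} and \ref{s5} contain the estimates for arbitrary entropy solutions, and Section \ref{s6} the main theorem. The Appendix proves a lemma on oscillatory entropies.

\section{The equations of radial elasticity}\label{s2}

We write $a=w_R$, $b=w/R$, $v=w_t$, $\delta=ab^2$, and
\[
\Phi=\tfrac12a^2+b^2+h(\delta),\qquad \sigma=\Phi_a=a+b^2h'(\delta),\qquad c^2=\Phi_{aa}=1+b^4h''(\delta).
\]
Thus $c\ge1$ and $c_a<0$. For $b$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{growth}
\begin{gathered}
c^2-1\asymp a^{-2-\gamma}+a^{\beta-2},\qquad a|(c^2)_a|+a^2|(c^2)_{aa}|+|(c^2)_b|\lesssim c^2-1,\\
1+|\sigma|\asymp ac^2\asymp a+a^{-1-\gamma},\qquad |\Phi_b|+|\delta h'|+|h|\lesssim a^\beta+a^{-\gamma}.
\end{gathered}
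\end{equation}
Integrals in $R$ are over $(\eps,\infty)$ unless limits are shown, and $\|\cdot\|$ applied to a function of $R$ is the norm of $L^2(R^2dR)$.

\subsection{The energy}

Set $p=h'(\lambda^3)$ and
\begin{gather*}
e=\tfrac12(a-\lambda)^2+(b-\lambda)^2+h(\delta)-h(\lambda^3)-p(\delta-\lambda^3)\ge0,\\
Z=(h'(\delta)-p)(\delta-\lambda^3)\ge0,\qquad n(b)=\lambda(b-\lambda)+\tfrac p3(b^3-\lambda^3).
\end{gather*}
Then
\begin{equation}\label{null}
\Phi-\Phi(\lambda,\lambda)=e+3n+(a-b)n'=e+R^{-2}(R^3n)_R .
\end{equation}
The energy relative to the uniform state is therefore
\[
E=G-\eps^3n(r/\eps),\qquad\text{where}\quad G=K+\int R^2e\,dR,\quad K=\tfrac12\|v\|^2 .
\]
For increasing $w$ with $G<\infty$ we have
\begin{equation}\label{elem}
R^3(b-\lambda)^2\lesssim G,\qquad r^5\lesssim\eps^5+\|w-\lambda R\|^2,\qquad |h'-p|\lesssim Z+\sqrt e .
\end{equation}
The first bound follows by integrating $(R^3(b-\lambda)^2)_R$. The second holds because $w-\lambda R\ge r/2$ for $R\le r/2\lambda$. The third is for $b$ in a compact set, and follows by separating $\delta<\lambda^3/2$ from $\delta\ge\lambda^3/2$.

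For $\phi$ vanishing at large $R$,
\begin{equation}\label{rel}
\begin{aligned}
\int(R^2\sigma\phi_R+R\Phi_b\phi)={}&\int R^2\Big[(a-\lambda)\phi_R+2(b-\lambda)\frac\phi R\Big]\\
&+\int(h'-p)(w^2\phi)_R-(\lambda\eps^2+pr^2)\phi(\eps).
\end{aligned}
\end{equation}
We shall use this with
\begin{equation}\label{mult}
\phi=\psi(R)\,(w-\lambda^3R^3/w^2),\qquad |R\psi'|\le\psi\le1 .
\end{equation}
Suppose $b\ge b_0>0$ and $r\ge\lambda\eps/2$. Then $|\phi|\lesssim\psi R|b-\lambda|$, $|\partial\phi/\partial w|\lesssim1$, and the right side of \eqref{rel} equals
\begin{equation}\label{rel2}
\int R^2\big[3\psi Z+R\psi'(b^3-\lambda^3)(h'-p)\big]dR+O(G+r^3).
\end{equation}

\subsection{Equilibria and the critical stretch}

The radial Cauchy stress is $T=\sigma/b^2$. It determines $a=a(T,b)$. Equilibria solve $Rb_R=a-b$ and $T_R=2R^2(b^2-a^2)/w^3$. Their orbits therefore lie on solutions of
\begin{equation}\label{ode}
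\frac{dT}{db}=-\frac{2(a+b)}{b^3}.
\end{equation}

\begin{lemma}\label{static}
For each $\lambda>0$, the solution $T_\lambda$ of \eqref{ode} with $a=\lambda$ at $b=\lambda$ exists on $(0,\infty)$. It decreases to a limit $P(\lambda)$, and
\begin{equation}\label{Tb}
0<T_\lambda(b)-P(\lambda)\le4/b\qquad\text{for }b\ge\lambda .
\end{equation}
The function $P$ is an increasing homeomorphism of $(0,\infty)$ onto $\RR$. An equilibrium with $b\to\lambda$ as $R\to\infty$ satisfies $T=T_\lambda(b)$.
\end{lemma}

\begin{proof}
If $h'(\delta_0)=0$, then $a\le\max(b^2|T|,\delta_0/b^2)$, so solutions are global. Wherever $a=b$ one computes $da/db=-2$. Hence a solution meets the diagonal at most once, and $a\le b$ for $b\ge\lambda$. This gives \eqref{Tb}. It follows that $P$ is continuous. Since $T_\lambda(\lambda)=1/\lambda+h'(\lambda^3)$, it also follows that $P\to-\infty$ as $\lambda\to0$ and $P\to\infty$ as $\lambda\to\infty$.

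As $b\to\infty$, $\delta$ stays bounded, so $\partial a/\partial T=b^2/c^2=O(b^{-2})$. The difference of two solutions thus solves a linear equation with integrable coefficient and cannot tend to zero. So $P$ is injective. Finally, if $b\to\lambda$ as $R\to\infty$, then $a-b\to0$ along a sequence, which identifies the orbit.
\end{proof}

The zero of $P$ is the far-field stretch of an equilibrium with a stress-free cavity. It is Ball's critical stretch $\lc$, which by \cite{MT} is also the bifurcation point of the self-similar solutions.

Let $\bar\sigma(b)=b^2T_\lambda(b)$, let $\bar a(b)$ be the corresponding radial stretch, and put
\[
\alpha=a-\bar a,\qquad\kappa=b-\bar a,\qquad\varsigma=\sigma-\bar\sigma,\qquad X=\Phi(a,b)-\Phi(\bar a,b)-\bar\sigma\alpha\ge0 .
\]
From \eqref{ode},
\begin{equation}\label{field}
\Phi_b(\bar a,b)=2\bar\sigma-\kappa\bar\sigma',\qquad\kappa(\lambda)=0,\qquad\bar a'(\lambda)=-2,\qquad\kappa'(\lambda)=3 .
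\end{equation}
Hence $f=\frac13(\Phi(\bar a,b)+\kappa\bar\sigma)$ satisfies $f'=\bar\sigma$ and $\Phi=X+R^{-2}(R^3f)_R$. Comparing with \eqref{null} and using $f-f(\lambda)-n=O((b-\lambda)^2)$, we obtain
\begin{equation}\label{calib}
E=K+\int R^2X\,dR-\eps^3\int_\lambda^{r/\eps}b^2T_\lambda(b)\,db .
\end{equation}
This is the field theory representation of the energy, in the manner of Sivaloganathan \cite{S2}.

\subsection{Entropy solutions}

Let $\eta,q$ be functions of $(v,a,b)$ with $q_v=-\eta_a$ and $q_a=-c^2\eta_v$. Smooth solutions satisfy $\eta_t+q_R=s$, where
\[
Rs=\eta_bv+q_b(a-b)+2\eta_v(a-b)(1+b\delta h'').
\]
We put $\|\eta\|_*=\sup(|\eta_{vv}|+|\eta_{va}|/c)$, the supremum being over all $v,a$ and over the range of $b$ in the region considered. The Hessian of $\eta$ in $(v,a)$ is bounded by $\|\eta\|_*$ times that of the energy $\frac12v^2+\Phi$.

A \emph{Fourier entropy} is a finite linear combination of pairs
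\begin{equation}\label{fourier}
\eta=e^{ikv}y,\qquad q=\frac ik e^{ikv}y_a,\qquad y_{aa}+k^2c^2y=0,\qquad k\in\RR\setminus\{0\},
\end{equation}
where the data of $y$ at $a=\lambda$ are $C^3$ functions of $b$. Introduce
\[
z=\int_\lambda^ac\,da,\qquad\vartheta=\frac{c_a}{2c^2}<0,\qquad\zeta=a^{\beta-1}+a^{-\gamma/2},
\]
and define $U,V$ by $y=c^{-1/2}(U+V)$, $y_a=ikc^{1/2}(U-V)$. For two pairs \eqref{fourier} with frequencies $k$ and $l$,
\begin{equation}\label{comm}
\eta_1q_2-\eta_2q_1=2e^{i(k+l)v}(U_1V_2-U_2V_1).
\end{equation}

\begin{lemma}\label{wkb}
Let $b$ range over a compact set.
\begin{itemize}
\item[(i)] For fixed $k$, $\;c^{1/2}|y|+c^{-1/2}|y_a|\lesssim1$ and $c^{1/2}|y_b|+c^{-1/2}|y_{ab}|\lesssim\zeta$.
\item[(ii)] Let $\iota\in\{0,1\}$, and let $U_k=1$, $V_k=\iota\vartheta(0)/2ik$ at $z=0$. Then $|U_k|+|kV_k|\lesssim1$ uniformly for large $|k|$. As $|k|\to\infty$, pointwise in $z$,
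\[
U_k=e^{ikz}+o(1),\qquad 2ikV_k=\vartheta(z)e^{ikz}-(1-\iota)\vartheta(0)e^{-ikz}+o(1).
\]
If $\iota=0$, then also $|U_k-e^{ikz}|\lesssim z^2$ uniformly for large $|k|$.
\end{itemize}
\end{lemma}

The proof is in the Appendix. By (i) and \eqref{growth}, a Fourier entropy satisfies, for $b$ in a compact set,
\begin{equation}\label{entb}
|\eta|+\|\eta\|_*\lesssim1,\qquad|q|^2\lesssim1+a^{-1-\gamma/2},\qquad R|s|\lesssim\zeta|v|+a^\beta+a^{-1/2-3\gamma/4}.
\end{equation}

\begin{definition}\label{def}
Let $w>0$ be continuous and locally $H^1$ on $[\eps,\infty)\times\RR$, with $w=\lambda R$ for $t\le0$ and $a>0$ a.e. Suppose that on bounded time intervals $G$ is essentially bounded and $\iint R^2Z<\infty$. We call $w$ an \emph{entropy solution} if there are nonnegative measures $\mu$ and $\fd=\fd_t\,dt$ on $(\eps,\infty)\times[0,\infty)$ such that the following hold.
\begin{itemize}
\item[(S1)] If $\phi=\varphi(R,t,w(R,t))$, with $\varphi\in C^1$ vanishing for large $R$ and for large $t$, then
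\[
\int_0^\infty\!\!\int(R^2v\phi_t-R^2\sigma\phi_R-R\Phi_b\phi)\,dR\,dt=0 .
\]
\item[(S2)] $E(t)+\fd_t((\eps,\infty))+\mu((\eps,\infty)\times[0,t])\le0$ for a.e. $t>0$.
\item[(S3)] $R^2|\eta_t+q_R-s|\le\|\eta\|_*\,\mu$ in $R>\eps$, for every Fourier entropy.
\item[(S4)] There are measures $|\fp|\le\fd$ and $|\fm|\le\mu$ such that, in $R>\eps$,
\[
R^2\Big[(av)_t-\big(\tfrac12v^2+a\sigma-\Phi\big)_R-\frac2R(a^2-b^2)\Big]=\fd_R-\fp_t+\fm .
\]
\end{itemize}
\end{definition}

Condition (S1) is the equation together with the boundary condition, and it contains no defect term. The measure $\mu$ is the dissipation, and (S4) is the balance law for the entropy $av$. The measure $\fd$ allows for energy carried by waves of unbounded amplitude.

Piecewise smooth solutions with Lax shocks are entropy solutions with $\fd=0$. Indeed, the production of $\eta$ at a shock is an integral of the relative entropy along the shock curve \cite{L}, and so it is at most $\|\eta\|_*$ times the dissipation of energy. The class of entropy solutions is invariant under the scaling $w\mapsto w(\rho R,\rho t)/\rho$, $\eps\mapsto\eps/\rho$.

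\section{Construction of entropy solutions}\label{s3}

\subsection{Compactness}

\begin{proposition}\label{cc}
Let $O\Subset\{R>0\}$ be open, and let $w>0$ be continuous on $\overline O$ and in $H^1(O)$. Suppose that $b^n\to w/R$ uniformly, that $(v^n,a^n)\rightharpoonup(w_t,w_R)$ in $L^2(O)$, and that $a^n>0$ with $(a^n)^{-1-\gamma}$ bounded in $L^1(O)$. Suppose that for every Fourier entropy
\[
\eta^n_t+q^n_R-s^n=R^{-2}\fm^n+f^n+g^n_t,\qquad|\fm^n|\le\|\eta\|_*\,\mu^n,
\]
where $f^n\to0$ in $L^1$, $g^n\to0$ in $L^2$, and the measures $\mu^n$ are bounded and converge weakly to $\mu$. Then $(v^n,a^n)$ converges in measure, and in $O$ the function $w$ satisfies (S3) and the identity in (S1), taken over all times.
\end{proposition}

\begin{proof}
{\it Step 1: strong convergence.} By \eqref{entb}, $(\eta^n,q^n)$ is bounded in $L^{2+\nu}$ and $s^n$ in $L^{1+\nu}$, for some $\nu>0$. Murat's lemma \cite{Mu} states that a sequence bounded in $W^{-1,2+\nu}$, which is the sum of a bounded sequence of measures and a sequence compact in $H^{-1}$, is compact in $H^{-1}_{loc}$. The div--curl lemma \cite{T} therefore applies.

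The Young measure $\av\cdot$ of a subsequence of $(v^n,a^n)$ is a probability measure on $\RR\times(0,\infty)$. At almost every point it satisfies
\[
\av{\eta_1q_2-\eta_2q_1}=\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1}
\]
for all pairs \eqref{fourier} with rational frequencies, $b$ being fixed. Take the pairs of Lemma \ref{wkb}(ii) with $\iota=1$, and denote the left side by $\Omega(k,l)$. It is a $2\times2$ determinant, so it obeys Pl\"ucker's identity
\[
\Omega(k,-k)\Omega(l,-l)-\Omega(k,l)\Omega(-k,-l)+\Omega(k,-l)\Omega(-k,l)=0 .
\]
(A related three-term identity is used in \cite{LPS}.) Put $\Gamma(m)=\av{\vartheta e^{im(v+z)}}$. By \eqref{comm} and dominated convergence,
\[
\Omega(k,l)=\Gamma(k+l)\Big(\frac1{il}-\frac1{ik}\Big)+o\Big(\frac1{|k|}\Big)\qquad\text{as }|k|\to\infty,\ |l|=|k|+O(1).
\]
Take $l=k+m$, multiply Pl\"ucker's identity by $k^2$, and let $k\to\infty$. This gives $|\Gamma(m)|=|\Gamma(0)|$ for all rational $m$. Since $\vartheta<0$, $v+z$ is constant on the support of the Young measure. The reflection $v\mapsto-v$ gives the same for $v-z$. So the Young measure is a Dirac mass, and (S3) passes to the limit.

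{\it Step 2: the momentum equation.} Let $y$ solve the equation in \eqref{fourier} with $y=1$, $y_a=0$ at $a=\lambda$, and $0<k\le1$. For any real solution, $N=(k^2y^2+y_a^2/c^2)^{1/2}$ is nondecreasing in $a$ and $cN$ is nonincreasing. So $N$ grows by at most the factor $c(\lambda,b)$ as $a$ moves away from $\lambda$. Using the equation, and Duhamel's formula for $y_b$, we get uniformly in $k$
\[
N\lesssim k,\qquad|y_a|\lesssim k^2(1+|\sigma|),\qquad k|y_b|+|y_{ab}|/c\lesssim k^2\zeta .
\]
Consider $\eta=k^{-1}y\sin kv$, with flux $q=k^{-2}y_a\cos kv$. Then $\|\eta\|_*\lesssim k$, and
\[
|\eta|(1+|v|)+|q|(1+a)+|s|\lesssim v^2+a^2+a^{-1-\gamma}\in L^1(O).
\]
For fixed $k$ we have $\eta,q\in L^2$, so (S3) may be tested with the continuous $H^1$ function $R^2\phi$. As $k\to0$, $\eta\to v$ and $q\to\sigma(\lambda,b)-\sigma$, while
\[
Rs\to\sigma_b(\lambda,b)(a-b)+2\sigma-\Phi_b .
\]
Dominated convergence gives the identity in (S1).
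\end{proof}

\subsection{Time discretization}

\begin{theorem}\label{exist}
For every $\eps>0$ there is an entropy solution.
\end{theorem}

\begin{proof}
In this proof constants may depend on $\eps$ and on a time horizon $t^*$. Let $\tau$ be small, $w^0=\lambda R$ and $v^0=0$. Let $w^j$ minimize
\[
\int_\eps^{1/\tau}R^2\Big[\frac{(w-w^{j-1}-\tau v^{j-1})^2}{2\tau^2}+\Phi\Big]dR
\]
among $H^1$ functions with $a>0$ a.e., $w(1/\tau)=\lambda/\tau$ and $w(\eps)\ge\lambda\eps/2$. A minimizer exists by the direct method. Set $v^j=(w^j-w^{j-1})/\tau$, extend by the uniform state, and write $\Delta$ for the increment from $j-1$ to $j$.

{\it Step 1: estimates.} Assume that $j\tau\le t^*$ and $E^i\le\tau^{1/8}$ for $i<j$. By \eqref{elem},
\[
\|v^i\|^2\le2G^i\lesssim1+\|w^i-\lambda R\|^{6/5}.
\]
The discrete Gronwall lemma then bounds $\|w^i-\lambda R\|$ and $G^i$ for $i<j$. Comparison of $w^j$ with $w^{j-1}$ gives
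\[
\tfrac12\|\Delta v\|^2+E^j-K^j\le E^{j-1}.
\]
With \eqref{elem} this bounds $G^j$, and so $b^j$ lies in a fixed compact set. With \eqref{calib} it gives $w^j(\eps)>\lambda\eps/2$, because $T_\lambda>0$ on $(0,\lambda]$.

Use variations whose derivative is supported in $\{1/m<a^j<m\}$, and let $m\to\infty$. We find that $\sigma^j$ is absolutely continuous and
\begin{equation}\label{EL}
R^2\Delta v/\tau=(R^2\sigma^j)_R-R\Phi_b^j,\qquad\sigma^j(\eps)=0 .
\end{equation}
In particular $a^j$ is positive and absolutely continuous. Put
\[
d^j=\tfrac12(\Delta v)^2+\int_{a^j}^{a^{j-1}}(a^{j-1}-\xi)\,c^2(\xi,b^j)\,d\xi,\qquad D^j=\int R^2d^j\,dR .
\]
Multiplying \eqref{EL} by $\Delta w$ gives, with $\tilde b$ between $b^{j-1}$ and $b^j$,
\[
\Delta E+D^j=\int R^2\big(\Phi_b(a^{j-1},\tilde b)-\Phi_b(a^j,b^j)\big)\Delta b\,dR .
\]
Let $\omega=1+e^j+e^{j-1}$. The difference in the integrand is $\lesssim\omega|\Delta b|+\sqrt{\omega d^j}$. Indeed $|\Phi_{bb}|\lesssim\omega$. If $a^j/a^{j-1}\in[\frac12,2]$, use $|\Phi_{ab}|\lesssim ac^2\lesssim c\sqrt\omega$. Otherwise $d^j\gtrsim\omega\gtrsim|\Phi_b|$.

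Moreover $\|\Delta b\|\lesssim\tau$, and $\sup|\Delta b|^2\lesssim\|\Delta w\|\,\|\Delta a\|\lesssim\tau\sqrt{D^j}$. Hence
\[
\Delta E+D^j\lesssim\tau^2+\tau(D^j)^{1/2}+\tau^{1/2}(D^j)^{3/4}.
\]
Young's inequality and summation yield
\begin{equation}\label{dE}
E^j+(1-\tau^{1/4})\sum_{i\le j}D^i\le C\tau^{1/4}.
\end{equation}
This closes the induction. Next multiply \eqref{EL} by \eqref{mult} with $\psi=1$, and sum by parts in $j$. By \eqref{rel2}, $\sum_j\tau\int R^2Z^j\le C$.

{\it Step 2: convergence.} Denote piecewise constant interpolants by a superscript $\tau$. Along a subsequence, $w^\tau\to w$ locally uniformly up to $R=\eps$, and $R^2d^\tau/\tau\rightharpoonup\mu$. By \eqref{dE}, $\Delta v$ and $\Delta a$ tend to zero in $L^2$ of space-time. For a Fourier entropy, Taylor's formula and \eqref{EL} give
\[
|\Delta\eta/\tau+q^j_R-\tilde s^j|\le\|\eta\|_*\,d^j/\tau .
\]
Here $\tilde s^j$ is $s^j$ with $\eta_b$ evaluated at $(v^{j-1},a^{j-1})$ and averaged between $b^{j-1}$ and $b^j$. By equi-integrability $\tilde s^\tau-s^\tau\to0$ in $L^1_{loc}$. The piecewise linear and piecewise constant interpolants of $\eta^j$ differ by $o(1)$ in $L^2_{loc}$. So Proposition \ref{cc} applies. It gives convergence in measure, (S3), and (S1) for $\varphi$ supported in $R>\eps$.

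{\it Step 3: concentrations.} On $R\ge\eps$, $t\ge0$, let $\pi,\fd_v,\fd_a,\fp$ be the weak limits of
\[
R^2(\sigma-\sigma^\tau),\qquad R^2(v^\tau-v)^2,\qquad R^2(a^\tau-a)^2,\qquad R^2(a^\tau-a)(v^\tau-v).
\]
The stress can concentrate only where $a\to0$, and there $|\sigma|\lesssim Z$. Hence $\pi\ge0$ has finite mass on bounded time intervals. By \eqref{growth}, $\Phi_b$, $\delta h'$ and $h$ are locally equi-integrable. Let $\mathcal L(\varphi)$ be the left side of (S1). Testing \eqref{EL} with $\varphi(R,j\tau,w^j)$ and passing to the limit gives
\[
\mathcal L(\varphi)+\int\varphi_R\,d\pi+\int\varphi_w\,d(\fd_v-\fd_a)=0 .
\]
In $R>\eps$ we know $\mathcal L=0$. Taking $\varphi$ independent of $w$ shows that $\pi_R=0$ there, so $\pi=0$ there by finiteness of its mass. It follows that $\fd_v=\fd_a=:\fd$ in $R>\eps$, and $|\fp|\le\fd$.

The scheme also satisfies
\begin{equation}\label{dEsh}
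\Delta(av)/\tau=\big(\tfrac12v^2+a\sigma-\Phi\big)^j_R+\frac2R(a^2-b^2)^j-\Delta a\,\Delta v/\tau,\qquad|\Delta a\,\Delta v|\le d^j .
\end{equation}
Its limit is (S4), and the limit of \eqref{dE} is (S2).

It remains to treat the boundary. Test \eqref{dEsh} with $\min(1,(R-\eps)/\rho)$ times a fixed cutoff. This bounds the integral of $\frac12v^2+a\sigma-\Phi$ over the layer $R<\eps+\rho$, with a cutoff in time, by $C\rho$. As $a\sigma-\Phi-\frac12a^2$ is equi-integrable, $\fd_v$ and $\fd_a$ have no mass on $R=\eps$. Finally take $\varphi=\rho\,\varphi_1(t)\varphi_2((R-\eps)/\rho)$ with $\varphi_2'(0)=1$, and let $\rho\to0$. This shows that $\pi$ has no mass on $R=\eps$ either. Hence (S1) holds.
\end{proof}

\section{Estimates for the motion of the cavity}\label{s4}

From now on $w$ is an arbitrary entropy solution, and constants do not depend on $w$ or $\eps$. Identities integrated over a time interval are justified by cutoffs in time. Their endpoint terms will always be bounded by continuous functions of $t$.

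\subsection{Uniform bounds}

\begin{lemma}\label{basic}
There are $b_0,c_1>0$ such that
\begin{gather}
r\ge\lambda\eps,\qquad G(t)+\fd_t((\eps,\infty))+\mu((\eps,\infty)\times[0,t])\lesssim r(t)^3\quad\text{a.e.},\label{Gr}\\
|b-\lambda|\lesssim(r/R)^{3/2},\qquad b\ge b_0,\label{br}\\
\tfrac12r(t)\le r(t')\le2r(t)\qquad\text{for }0\le t\le t'\le t+c_1r(t).\label{doub}
\end{gather}
\end{lemma}

\begin{proof}
Since $E\le0$ and $T_\lambda>0$ on $(0,\lambda]$, \eqref{calib} gives $r\ge\lambda\eps$. Then (S2) gives \eqref{Gr}. The bounds \eqref{br} follow from \eqref{elem} and $w\ge r$.

Let $\rho=r(t)$, and consider times at which $r\in[\rho/2,2\rho]$. For large $M$,
\[
w^3-r^3=3\int_\eps^RR^2\delta\le M(R^3-\eps^3)+CM^{1-\beta}G .
\]
Choosing $M$ large and then $\theta$ small, we get $r\le w\le1.1\,r$ for $R\le\eps+2\theta\rho$. The mean of $w$ over $(\eps+\theta\rho,\eps+2\theta\rho)$ has time derivative $O((\theta\rho)^{-3/2}\sqrt G)=O(1)$. This mean must change by at least $0.4\rho$ before $r$ leaves $[\rho/2,2\rho]$, which proves \eqref{doub}.
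\end{proof}

\begin{lemma}\label{stress}
There is $N_0$ such that, if $L\ge N_0\max_{[t_1,t_2]}r$, then
\[
\int_{t_1}^{t_2}\!\!\int_\eps^LR^2Z\,dR\,dt\lesssim\int_{t_1}^{t_2}r^3dt+L\big(r(t_1)^3+r(t_2)^3\big).
\]
\end{lemma}

\begin{proof}
Use \eqref{mult} in (S1) with $\psi=\min(1,L/R)$. This is permitted after rewriting (S1) by \eqref{rel} and cutting off at large $R$, since $e$ and $Z$ are integrable. We have $|\int R^2v\phi|\lesssim LG$ and $|\int R^2v\phi_t|\lesssim G$. On the support of $\psi'$, $|b-\lambda|$ is small if $N_0$ is large. There \eqref{elem} gives $|(b^3-\lambda^3)(h'-p)|\le Z+Ce$. The claim follows from \eqref{rel2} and \eqref{Gr}.
\end{proof}

\subsection{A supercritical cavity cannot be at rest}

\begin{lemma}\label{kin}
Let $\lambda>\lc$. There are $N_1,c_2>0$ such that for every $t_0\ge0$, with $\rho=r(t_0)$,
\[
\int_{t_0}^{t_0+c_1\rho}\!\!\int_\eps^{N_1\rho}R^2v^2\,dR\,dt\ge c_2\rho^4 .
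\]
\end{lemma}

\begin{proof}
Suppose not, and rescale so that $\rho=1$. We obtain solutions $w_n$ on a time interval $I$ of length $c_1$, with $\eps_n\to\eps_\infty\ge0$ and $\frac12\le r_n\le2$, such that $Rv_n\to0$ in $L^2$ on bounded sets. By Lemmas \ref{basic} and \ref{stress}, $a_n^2$ and $\sigma_n$ are locally bounded in $L^1$. Along a subsequence $w_n\to w(R)$ locally uniformly in $R>\eps_\infty$, and $b=w/R\to\lambda$ as $R\to\infty$.

Fix $0\le\varphi\in C_c^\infty(I)$ with integral one, and write $\av f=\int f\varphi\,dt$. By (S1),
\[
(R^2\av{\sigma_n})_R=R\av{\Phi_b}-R^2\int v_n\varphi'dt .
\]
The right side is locally equi-integrable. So a subsequence of $\av{\sigma_n}$ converges locally uniformly to an absolutely continuous function $\sigma_*$.

Let $0\le\chi\in C_c^\infty(\eps_\infty,\infty)$, and test (S1) with $\varphi\chi w_n$. This gives
\[
\int\chi R^2\av{\sigma_na_n}\to-\int w\,(\chi R^2\sigma_*)'=\int\chi R^2\sigma_*w' .
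\]
Define the continuous positive function $a_*$ by $\sigma(a_*,b)=\sigma_*$. It follows that
\[
\int\chi R^2\big\langle(\sigma(a_n,b_n)-\sigma(a_*,b_n))(a_n-a_*)\big\rangle\,dR\to0 .
\]
Since $\sigma_a\ge1$, we get $\int\chi R^2\av{(a_n-a_*)^2}\to0$. In particular $w'=a_*$.

Now test (S1) with $\varphi/w_n^2$ times an arbitrary function of $R$. For a.e. $R$,
\[
\av{T_n}(R)=\int_{\eps_n}^RR^2\Big[2\Big\langle\frac{b_n^2-a_n^2+v_n^2}{w_n^3}\Big\rangle-\int\frac{v_n\varphi'}{w_n^2}\,dt\Big]dR .
\]
Passing to the limit between two interior points shows that $w$ is an equilibrium. By Lemma \ref{static} its stress satisfies $T=T_\lambda(b)>P(\lambda)>0$. On the other hand, dropping $-a_n^2$ and using $R^2b_n^2/w_n^3=1/w_n\le2$ gives $T(R)\le4(R-\eps_\infty)$. These bounds are incompatible as $R\downarrow\eps_\infty$.
\end{proof}

\subsection{The scaling inequality}

\begin{proposition}\label{poho}
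Let $\lambda>\lc$. There is $C_1$ such that, if $C_1\eps\le r\le\ell$ on $[t_1,t_2]\subset[0,\infty)$, then
\begin{equation}\label{key}
\int_{t_1}^{t_2}r^3dt\le C_1\ell\,\big(r(t_1)^3+r(t_2)^3\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $L=\max(N_0,N_1)\ell$, $0<\theta<1$, and $L'=e^{2/\theta}L$. Take a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,L]$, $\chi=0$ beyond $L'$, and $|R\chi'|\le\theta$. Put $j=(R^3-\eps^3)\chi$ and
\[
M(t)=\int\chi v\big(R^3(b-a)+\eps^3a\big)dR-\int\frac j{R^2}\,d\fp_t .
\]
By \eqref{Gr}, $|M|\lesssim L'G+\eps^{5/2}\sqrt G+L'\fd_t((\eps,\infty))\lesssim L'r^3$.

Test (S1) with $\chi w$ and (S4) with $j/R^2$, and subtract. The second test function is allowed because it vanishes at $R=\eps$. Writing $\Phi_0=\Phi-\Phi(\lambda,\lambda)$, we obtain
\begin{align*}
M'={}&\int\chi R^2\big(\tfrac52v^2-3\Phi_0\big)+\int R^3\chi'\big(\tfrac12v^2+(a-b)\sigma-\Phi_0\big)+2\eps^3\int\chi\,\frac{a^2-b^2}R\\
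&-\eps^3\int\chi'\big(\tfrac12v^2+a\sigma-\Phi_0\big)+\int\Big(\frac j{R^2}\Big)'d\fd_t-\int\frac j{R^2}\,d\fm .
\end{align*}
By \eqref{null}, the first term equals
\[
4\int\chi R^2v^2-3\int\chi R^2\big(\tfrac12v^2+e\big)+3\eps^3n(r/\eps)+3\int R^3\chi'n .
\]
The two middle terms add up to at least $-3E\ge0$. This is where the sign of the energy is used. The last term combines with the second term of $M'$ to give $\int R^3\chi'B$, where
\[
B=\tfrac12v^2-e+(a-b)(a-\lambda)+Z-(b^3-\lambda^3)(h'-p).
\]
On the support of $\chi'$ we have $|B|\lesssim v^2+e+Z$, by \eqref{elem}.

Since $a^2-b^2\ge R(b^2)_R$ and $\chi'\le0$, the third term of $M'$ is at least $-2\eps r^2$. The fourth is $O(\eps^3+\theta G)$. The fifth is at least $-C\theta r^3$, because $(j/R^2)'\ge-\theta$. The time integral of the sixth is $O(L'r(t_2)^3)$. Integrating, and applying Lemma \ref{stress} with $L'$, we find
\begin{equation}\label{p1}
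\int_{t_1}^{t_2}\!\!\int_\eps^LR^2v^2\lesssim\int_{t_1}^{t_2}(\theta r^3+\eps r^2)\,dt+L'\big(r(t_1)^3+r(t_2)^3\big),
\end{equation}
with a constant independent of $\theta$.

Divide $[t_1,t_2]$ at the points $s_0=t_1$, $s_{i+1}=s_i+c_1r(s_i)$. Apply \eqref{doub} and Lemma \ref{kin} on each complete subinterval, and \eqref{doub} on the last one. This gives
\[
\int_{t_1}^{t_2}r^3dt\lesssim\int_{t_1}^{t_2}\!\!\int_\eps^LR^2v^2+r(t_2)^4 .
\]
Insert \eqref{p1}, fix $\theta$ small, and take $C_1$ large.
\end{proof}

\section{Necessity of growth}\label{s5}

Proposition \ref{poho} says nothing while $r$ is comparable to $\eps$. We now show that this stage ends after a time of order $\eps$.

\begin{proposition}\label{start}
Let $\lambda>\lc$. For every $N$ there is $\tau_N$ such that every entropy solution satisfies $r(t)\ge N\eps$ for some $t\le\tau_N\eps$.
\end{proposition}

\begin{proof}
Scale to $\eps=1$. Suppose there are solutions $w_n$ with $r_n\le N$ on $[0,t_n]$, where $t_n\to\infty$. On these intervals $G$, $\fd_t$ and $\mu$ are uniformly bounded, $b$ lies in a fixed compact set, and $|b-\lambda|\lesssim R^{-3/2}$. We omit the index $n$ from the fields.

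\smallskip
{\it Step 1: identities relative to the equilibria.} With the notation of \eqref{field}, put
\begin{align*}
Y&=\alpha\varsigma-X=\alpha\sigma-\Phi(a,b)+\Phi(\bar a,b)=\int_{\bar a}^a(\xi-\bar a)c^2\,d\xi,\\
Q&=\Phi_b(a,b)-\Phi_b(\bar a,b)-\bar\sigma'\alpha+\bar a'\varsigma=\int_{\bar a}^a(a-\xi)\big(\bar a'(c^2)_a+(c^2)_b\big)d\xi,
\end{align*}
where the integrands are evaluated at $(\xi,b)$. By \eqref{growth},
\begin{equation}\label{XY}
X+|Q|+|\varsigma-c^2(\bar a,b)\alpha|\lesssim Y,\qquad Y+\kappa^2\asymp e+Z .
\end{equation}
By (S1), the momentum equation may be multiplied by functions of $(R,b)$. Multiply it by $\bar a(b)$ and subtract from (S4). Separately, multiply it by $R\kappa(b)$. Using \eqref{field} we obtain
\begin{align}
\Big(\alpha v+\frac\fp{R^2}\Big)_t&=\Big(\frac{v^2}2+Y+\frac\fd{R^2}\Big)_R+\frac1R\Big[(2+\bar a')\alpha\varsigma-\bar a'v^2-\kappa Q+\frac{2\fd}{R^2}\Big]+\frac\fm{R^2},\label{I1}\\
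(R^3\kappa v)_t&=(R^3\kappa\varsigma)_R+R^2\big[\kappa'(v^2-\alpha\varsigma)-\kappa Q\big].\label{I2}
\end{align}
In addition, $R\kappa_R=\kappa'(\alpha-\kappa)$.

\smallskip
{\it Step 2: time averages.} Fix $0\le\varphi\in C_c^\infty(0,1)$ with integral one, and let $\av f=t_n^{-1}\int f\varphi(t/t_n)\,dt$. With $c_0=c(\lambda,\lambda)$, define measures in $R$ by
\[
S_n=\av{\tfrac12v^2+Y}+\tilde\fd,\qquad\tilde\fd=\frac{\av\fd}{R^2},\qquad J_n=\tfrac13\av{\kappa\varsigma},\qquad m_n=\tfrac19c_0^2\av{\kappa^2}.
\]
Then $|J_n|\lesssim S_n+m_n$. By Lemma \ref{stress} and \eqref{XY},
\begin{equation}\label{fin}
\limsup_n\int_1^LR^2(S_n+m_n)\le C\qquad\text{for all }L,\text{ with $C$ independent of $L$}.
\end{equation}
After averaging, the time derivatives and $\fm$ give errors whose mass on $(1,L)$ is at most $C_L/t_n$. Up to such errors, with $D=R\partial_R$, we have $|DS_n|\le CS_n$ on $(1,\infty)$ and
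\begin{equation}\label{sys}
\begin{aligned}
DS_n&=-2\av{v^2}-2\tilde\fd+O(R^{-3/2})S_n,\\
DJ_n&=-3J_n+\av{X+Y-v^2}+O(R^{-3/2})S_n,\\
Dm_n&=2J_n-6m_n+O(R^{-3/2})(S_n+m_n).
\end{aligned}
\end{equation}
Pass to a subsequence along which $S_n,J_n,m_n$ converge weakly to measures $S,J,m$. The first equation gives
\begin{equation}\label{lower}
DS\ge-\tfrac{17}4S\qquad\text{for large }R .
\end{equation}

\smallskip
{\it Step 3: a positive combination.} Let $H_n=S_n-\frac59J_n-\frac12m_n$ and $3\le\varrho\le\frac92$. Up to the errors in \eqref{sys}, $DH_n+\varrho H_n=(\varrho-2)\tilde\fd+\av{\mathcal I}$, where
\[
\mathcal I=\Big(\frac\varrho2-\frac{13}9\Big)v^2+\Big(\varrho-\frac59\Big)Y-\frac59X-\Big(\frac59(\varrho-3)+1\Big)\frac{\kappa\varsigma}3+\frac{6-\varrho}{18}c_0^2\kappa^2 .
\]
The coefficient of $v^2$ is at least $\frac1{18}$. Let $R$ be large, so that $\kappa$ is small, and consider the other terms.

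If $|\alpha|\le\alpha_0$ with $\alpha_0$ small, they are close to a quadratic form in $x_1=c_0\alpha$ and $x_2=c_0\kappa/3$. This form is affine in $\varrho$. For $\varrho=3$ and $\varrho=\frac92$ it equals, respectively,
\[
\tfrac{17}{18}x_1^2-x_1x_2+\tfrac32x_2^2,\qquad\tfrac{61}{36}x_1^2-\tfrac{11}6x_1x_2+\tfrac34x_2^2 .
\]
Both are positive definite.

If $\alpha\le-\alpha_0$, then $X\le Y$, because $c$ decreases in $a$. If $\alpha\ge\alpha_1$ with $\alpha_1$ large, then $X\le2Y$, because $c\to1$. In both cases $|\kappa\varsigma|\lesssim|\kappa|Y$ is negligible. If $\alpha_0\le\alpha\le\alpha_1$, the term in $v^2$ dominates when $|v|$ is large.

Thus $\mathcal I\gtrsim v^2+Y+\kappa^2$ unless $(v,a)$ lies in a fixed compact set $\mathcal K\subset\{a>\lambda\}$. Let $\Pi$ be a weak limit of $\av{1_{\mathcal K}}dR$, and let $H$ be the limit of $H_n$. For large $R$, and any continuous $\varrho(R)\in[3,\frac92]$,
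\begin{equation}\label{pos}
DH+\varrho H\ge c_3(S+m)-C\Pi,\qquad c_3>0 .
\end{equation}

\smallskip
{\it Step 4: large amplitudes are rare.} Put $\Sigma(L)=(S+m)([L/2,4L])$. We claim that
\begin{equation}\label{rare}
\Pi([L,2L])\le o(1)\,\Sigma(L)\qquad\text{as }L\to\infty .
\end{equation}

Let $\eta_k$ be the entropies of Lemma \ref{wkb}(ii) with $\iota=0$. Fix $l>0$ and set
\[
\eta=\eta_{k+2l}-2\eta_{k+l}+\eta_k .
\]
For every $b$, both $\eta$ and its flux $q$ vanish to second order at $(v,a)=(0,\lambda)$. Together with \eqref{entb} and \eqref{XY}, this gives
\[
|\eta|\lesssim v^2+e,\qquad|q|+R|s|\lesssim v^2+Y+\kappa^2 .
\]
Let $\chi(R)$ be a cutoff equal to one on $[L,2L]$, supported in $(L/2,4L)$, with $|\chi'|\lesssim1/L$. By (S3), $(\chi\eta)_t+(\chi q)_R=f$ is a measure. Put $\Theta=\int^R\chi\eta$. With bars now denoting complex conjugation, we have the interaction identity
\[
\frac d{dt}\int\Theta\,\chi\bar\eta=\int\chi^2(\eta\bar q-\bar\eta q)+\int\Big(\int^Rf\Big)\chi\bar\eta+\int\Theta\bar f .
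\]
We apply it to mollifications, which is legitimate since $\eta\in L^\infty$ and $q\in L^2_{loc}$. Since $\int|\chi\eta|\,dR\lesssim L^{-2}$ at almost every time, averaging gives
\begin{equation}\label{bil}
\Big|\int\chi^2\av{\eta\bar q-\bar\eta q}\,dR\Big|\le C_{k,l}\Big(L^{-3}(S_n+m_n)([L/2,4L])+\frac{C_L}{t_n}\Big).
\end{equation}

Suppose \eqref{rare} fails along $L_i\to\infty$. Then $\Sigma(L_i)>0$, since $\Pi\lesssim S$ for large $R$. Define measures on the $(v,a)$ half-plane by
\[
\int g\,d\nu_i=\Sigma(L_i)^{-1}\int\chi^2\av{g(v,a)}\,dR ,
\]
using the solution $w_n$ with $n=n_i$ sufficiently large. The function $v^2+e(a,\lambda)$ has bounded integrals with respect to $\nu_i$. A subsequence converges vaguely, away from the point $(0,\lambda)$, to a measure $\nu$ with
\[
\nu(\mathcal K)>0,\qquad\int\min(1,v^2+z^2)\,d\nu<\infty .
\]
By \eqref{comm}, $\eta\bar q-\bar\eta q$ is bounded, and it vanishes to fourth order at $(0,\lambda)$. So no contribution is lost at that point or at infinity. Hence \eqref{bil} gives $\int(\eta\bar q-\bar\eta q)\,d\nu=0$, at $b=\lambda$, for all large $k$ and all $l$.

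Put $\psi_\pm=(e^{il(v\pm z)}-1)^2$. By \eqref{comm} and Lemma \ref{wkb}(ii),
\[
|k(\eta\bar q-\bar\eta q)|\le C_l\min(1,v^2+z^2),
\]
and as $k\to\infty$,
\[
k(\eta\bar q-\bar\eta q)=2i\operatorname{Re}\big[\vartheta(z)|\psi_+|^2-\vartheta(0)\bar\psi_+\psi_-e^{-2ikz}\big]+o(1).
\]
The bracket vanishes on $z=0$. Averaging over $k\in[k_0,2k_0]$ and letting $k_0\to\infty$, we get
\[
\int_{z\ne0}\vartheta|\psi_+|^2d\nu=0\qquad\text{for every }l .
\]
Since $\vartheta<0$, this means $v+z=0$ $\nu$-a.e. on $\{z\ne0\}$. By reflection in $v$, also $v-z=0$ there. Hence $\nu(\{z\neq0\})=0$, which contradicts $\nu(\mathcal K)>0$. This proves \eqref{rare}.

\smallskip
{\it Step 5: conclusion.} For $M>1$ let $\xi=R^{7/2}(1+R/M)^{-3/2}$ and $\varrho=(R\xi)'/\xi\in(3,\frac92)$. Then $\xi(DH+\varrho H)=(R\xi H)_R$. Test \eqref{pos} with $\xi$, cut off near a large fixed radius. The cutoff at infinity can be removed by \eqref{fin}, and the term with $\Pi$ is absorbed by summing \eqref{rare} over dyadic intervals. We obtain $\int\xi S\le C$ uniformly in $M$. Therefore $\int R^{7/2}S<\infty$.

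By \eqref{lower}, $R^{17/4}S$ is nondecreasing for large $R$. Since $\int^\infty R^{-3/4}dR=\infty$, it follows that $S=0$ for large $R$.

Take $L>N_1N$ in this range. Test the inequality $|DS_n|\le CS_n$ with the function equal to $e^{C(R-1)}-1$ on $[1,L]$ and decreasing linearly to zero on $[L,L+1]$. This gives
\[
S_n((1,L))\le C_L\,S_n([L,L+1])+o(1)\to0 .
\]
But Lemma \ref{kin}, summed over consecutive time intervals, shows that $\int_1^LR^2\av{v^2}\,dR$ is bounded below. This is a contradiction.
\end{proof}

\section{The critical stretch for the growth of a void}\label{s6}

\begin{theorem}\label{main}
Assume (H0)--(H2) and $\Phi_a(\lambda,\lambda)>0$. There is a constant $C=C(h,\lambda)$ such that, for every $\eps>0$, every entropy solution of \eqref{pde}, \eqref{void} and every $t\ge0$:
\begin{itemize}
\item[(i)] if $\lambda<\lc$, then $\lambda\eps\le r(t)\le C\eps$;
\item[(ii)] if $\lambda=\lc$, then $\lambda\eps\le r(t)\le C(\eps+\eps^{1/3}t^{2/3})$;
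\item[(iii)] if $\lambda>\lc$, then $C^{-1}(\eps+t)\le r(t)\le C(\eps+t)$.
\end{itemize}
\end{theorem}

\begin{proof}
{\it Upper bounds.} By \eqref{calib}, \eqref{Tb} and $E\le0$,
\[
0\le K\le\tfrac13P(\lambda)(r^3-\lambda^3\eps^3)+2\eps r^2 .
\]
If $P(\lambda)<0$, this gives (i). If $P(\lambda)\ge0$, put $\rho=(\eps^{5/2}+\|w-\lambda R\|)^{2/5}$. Then $r\lesssim\rho$ by \eqref{elem}, and $\rho^{3/2}\rho'\lesssim\sqrt K$. Hence $\rho'\lesssim\sqrt{P(\lambda)}+\sqrt{\eps/\rho}$, and
\[
r\lesssim\eps+\eps^{1/3}t^{2/3}+\sqrt{P(\lambda)}\,t .
\]
This proves (ii) and the upper bound in (iii).

{\it No collapse.} Let $\lambda>\lc$ and $\ell(t)=\max_{[0,t]}r$. Choose $\theta<\frac12$ with $2C_1\theta^3<c_1/8$, and then $N$ with $\theta N>\max(C_1,\lambda)$. By Proposition \ref{start}, $\ell(t_*)\ge N\eps$ for $t_*=\tau_N\eps$. We claim that
\begin{equation}\label{noc}
r(t)\ge\theta\ell(t)\qquad\text{for }t\ge t_* .
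\end{equation}
Suppose this fails at $t$. Write $\ell=\ell(t)$ and choose $t_0\le t$ with $r(t_0)=\ell$. Let $[t_1,t_2]\ni t_0$ be the largest subinterval of $[0,t]$ on which $r\ge\theta\ell$. Since $r(0)=\lambda\eps<\theta\ell$ and $r(t)<\theta\ell$, we have $r(t_1)=r(t_2)=\theta\ell$. By \eqref{doub} the interval contains $[t_0,t_0+c_1\ell]$, where $r\ge\ell/2$. Then \eqref{key} gives
\[
\tfrac18c_1\ell^4\le\int_{t_1}^{t_2}r^3dt\le2C_1\theta^3\ell^4,
\]
contrary to the choice of $\theta$.

{\it Linear growth.} By \eqref{noc}, $r\ge C_1\eps$ for $t\ge t_*$, so \eqref{key} applies on $[t_*,t]$. For $I(t)=\int_{t_*}^t\ell^3$ it gives
\[
I\le2C_1\theta^{-3}\ell^4=2C_1\theta^{-3}(I')^{4/3}.
\]
Since $I>0$ for $t>t_*$, we get $I\gtrsim(t-t_*)^4$. Hence $r(t)\ge\theta\ell(t)\gtrsim t-t_*$. Together with $r\ge\lambda\eps$ and $t_*=\tau_N\eps$, this proves (iii).
\end{proof}

\begin{corollary}\label{select}
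For each $\eps>0$ let $w^\eps$ be any entropy solution, for instance that of Theorem \ref{exist}.
\begin{itemize}
\item[(i)] If $\lambda\le\lc$, then $w^\eps\to\lambda R$ as $\eps\to0$, in the sense that $G^\eps\to0$ in $L^\infty(0,t)$ for every $t$.
\item[(ii)] If $\lambda>\lc$, every sequence $\eps\to0$ has a subsequence along which $w^\eps$ converges locally uniformly in $R>0$ and $(v^\eps,a^\eps)$ converges a.e. Every such limit $w$ is a weak solution of \eqref{pde} in $R>0$, with $w=\lambda R$ for $t\le0$, $w_R>0$ a.e., $G(t)\le Ct^3$, and
\[
C^{-1}t\le w(0+,t)\le Ct\qquad\text{for all }t>0 .
\]
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem \ref{main} and \eqref{Gr}. For (ii), the bound $G^\eps\lesssim(\eps+t)^3$ gives compactness of $w^\eps$ in the locally uniform topology. Lemmas \ref{basic} and \ref{stress} verify the hypotheses of Proposition \ref{cc}, which gives a.e. convergence along a subsequence and the equation. The bound on $G$ and the positivity of $w_R$ follow from Fatou's lemma. Finally, $w^\eps(R,t)\ge r^\eps(t)\ge t/C$, while \eqref{br} at $R=t$ gives $w(0+,t)\le w(t,t)\le Ct$.
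\end{proof}

\section{Conclusions, open problems}

For radial motions, Theorem \ref{main} identifies $\lc$ as the threshold at which the uniform deformation loses stability under small voids. The mechanism is visible in \eqref{calib}. The number $P(\lambda)$ acts as a net traction on the cavity, and it changes sign at $\lc$. When it is positive the cavity cannot be at rest. Radiation then prevents it from oscillating or collapsing, and it expands at a linear rate.

A vanishing void thus selects a cavitating solution, whereas the averaging procedure of \cite{GT} favors the uniform one. There is no conflict, since the present model has no surface energy. A model with both a void and surface tension should depend on the relative size of the two effects.

Several questions are not settled here. We have not shown that the limit in Corollary \ref{select}(ii) is unique, or that it is the self-similar solution of \cite{PS1}. We have also not shown that the traction-free condition survives at $R=0$ in that limit. The lower bound on the cavity speed comes from compactness and is not explicit. Hypothesis (H2) excludes quadratic growth of $h$ at infinity and logarithmic growth at zero. Nonradial perturbations remain open.

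\section{Appendix}

\subsection{Proof of Lemma \ref{wkb}}

With primes denoting $d/dz$, the equation for $y$ becomes
\begin{equation}\label{dirac}
U'=ikU+\vartheta V,\qquad V'=-ikV+\vartheta U .
\end{equation}
So $|U|^2-|V|^2$ is constant. By \eqref{growth}, $\vartheta\to0$ as $a\to0$ and as $a\to\infty$, and
\[
|\vartheta_a|+c\vartheta^2\lesssim\frac{c^2-1}{a^2c^3}\lesssim\min(a^{\gamma/2-1},a^{\beta-4}).
\]
Hence $|\vartheta'|+\vartheta^2$ is integrable in $z$, with tails that are small uniformly in $b$. The function $\tilde V=V-\vartheta U/2ik$ solves
\begin{equation}\label{tV}
\tilde V'=-ik\tilde V-\frac{\vartheta'U+\vartheta^2V}{2ik}.
\end{equation}
For an interval $I\ni z_0$, put $A_I=\sup_I|\vartheta|+\int_I(|\vartheta'|+\vartheta^2)\,dz$. On $I$,
\[
|V|\le|V(z_0)|+\frac{A_I}{|k|}\sup_I(|U|+|V|),\qquad|U|\le|U(z_0)|+|V| .
\]
If $A_I\le|k|/4$, the solution is therefore bounded on $I$ by a constant times its size at $z_0$.

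For fixed $k$, apply this near the two ends of the $z$-line, and use continuous dependence on the remaining compact interval. This gives the first bound in (i). The function $y_b$ solves the equation for $y$ with right side $-2k^2cc_by$. Variation of constants gives the second bound, because $|\int_\lambda^a|c_b|\,da|\lesssim\zeta$.

For large $|k|$ we may take $I=\RR$, and we obtain $|U_k|+|kV_k|\lesssim1$. The first equation of \eqref{dirac} gives
\[
U_k-e^{ikz}=\int_0^ze^{ik(z-\xi)}\vartheta V_k\,d\xi=O(|z/k|).
\]
Insert this in \eqref{tV}. The Riemann--Lebesgue lemma yields
\[
2ik\tilde V_k=-(1-\iota)\vartheta(0)e^{-ikz}+o(1),
\]
which is the stated expansion. If $\iota=0$, the second equation of \eqref{dirac} gives $|V_k|\lesssim|z|$, and then $|U_k-e^{ikz}|\lesssim z^2$. \qed

\end{document}
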